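\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sing}{sing}

\title{Desingularizing Unstable Minimal Cones by Self-Expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We develop a multi-parameter min-max theory for self-expanders asymptotic to minimal cones with a symmetry that exchanges their two sides. It shows that the cone over any Lawson surface $\xi_{m,l}$ is the asymptotic cone of infinitely many smooth self-expanders in $\R^4$, and that these converge to the cone. A blow-up of them is a non-conical, possibly singular, entire minimal hypersurface with the same asymptotic cone. For $\xi_{g,1}$ it has at most finitely many singular points, and the cone is also a limit of smooth minimal hypersurfaces of the unit ball.
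\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
All hypersurfaces in this paper are properly embedded. A hypersurface $\Gamma\subset\R^{n+1}$ is called a \emph{self-expander} when
$$
\mathbf{H}_\Gamma=\frac{\mathbf{x}^\perp}{2}.
$$
This says that $s\mapsto\sqrt{s}\,\Gamma$ moves by mean curvature. It also says that $\Gamma$ is stationary for
$$
E[\Gamma]=\int_\Gamma e^{\frac{|\mathbf{x}|^2}{4}}\,d\cH^n.
$$
Let $\cC$ be the cone over a smooth closed hypersurface $L\subset\Sp^n$. We call $\Gamma$ \emph{smoothly asymptotic to} $\cC$ if $\rho\Gamma\to\cC$ in $C^\infty_{loc}(\R^{n+1}\setminus\{\mathbf 0\})$ as $\rho\to0^+$. Such self-expanders are the self-similar ways in which mean curvature flow can smooth the vertex of $\cC$. For $n\le 6$ one of them is obtained by minimization \cite{Ilmanen,Ding}. Bernstein and Wang \cite{BWMountain} proved by a mountain-pass argument that two ordered strictly stable ones force a third.

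We study the higher min-max values when $\cC$ is minimal. In that case $\cC$ is itself a singular self-expander, and one may ask whether it is a limit of smooth ones. This is a version of an older question: which minimal cones are limits of smooth minimal hypersurfaces, and which are tangent cones at infinity of non-conical entire ones? Hardt and Simon \cite{HardtSimon} settled this for area-minimizing cones; see also \cite{ZWang}. When $3\le n\le6$, however, every non-flat minimal cone with smooth link has infinite Morse index \cite{Simons}. For unstable cones the known constructions reduce the problem to an ODE and so require a large continuous symmetry group. Our method uses only a finite group.

Let $\cG\subset O(n+1)$ be finite, let $\sigma\colon\cG\to\{\pm1\}$ be a surjective homomorphism and put $G=\ker\sigma$. A set $A\subset\Sp^n$ is \emph{$\sigma$-equivariant} if, up to null sets, $gA=A$ for $g\in G$ and $gA=\Sp^n\setminus A$ for $g\in\cG\setminus G$. A \emph{$\sigma$-minimizer} is a $\sigma$-equivariant set of least perimeter. The pair $(\cG,\sigma)$ is \emph{admissible} if every $\sigma$-minimizer has smooth boundary and no hemisphere is $\sigma$-equivariant. The boundary of a $\sigma$-minimizer is then a connected minimal hypersurface that is not an equator.

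\begin{thm}\label{MainThm}
Let $3\le n\le6$ and let $(\cG,\sigma)$ be admissible. There is a $\sigma$-minimizer such that the cone $\cC$ over its boundary has the following properties.
\begin{enumerate}
\item There are infinitely many smooth, connected, $G$-invariant self-expanders $\Gamma_k$ smoothly asymptotic to $\cC$. They converge to $\cC$ as varifolds, and smoothly away from the origin. Their Morse indices tend to infinity.
\item For suitable $\rho_k\to0$, a subsequence of $\rho_k^{-1}\Gamma_k$ converges to a stationary integral varifold $V$ in $\R^{n+1}$ that is not a cone about any point. Outside a ball, $V$ is a smooth hypersurface of multiplicity one that is smoothly asymptotic to $\cC$.
\item If $\cC$ has density less than $2$, then $\sing V$ has Hausdorff dimension at most $n-3$ and is finite when $n=3$. In this case $\cC\cap B_1$ is also a varifold limit of smooth minimal hypersurfaces of $B_1$.
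\end{enumerate}
\end{thm}

The theorem applies to all the embedded minimal surfaces $\xi_{m,l}\subset\Sp^3$ constructed by Lawson \cite{Lawson}. Recall that $\xi_{m,l}$ has genus $ml$.

\begin{cor}\label{LawsonCor}
Items (1) and (2) of Theorem \ref{MainThm} hold for the cone over $\xi_{m,l}$, for all $m,l\ge1$. Moreover, for every $g\geq1$:
\begin{enumerate}
\item[(a)] The cone over $\xi_{g,1}$ is a varifold limit of smooth minimal hypersurfaces of the unit ball of $\R^4$.
\item[(b)] It is the asymptotic cone of a non-conical entire minimal hypersurface in $\R^4$ with at most finitely many singular points.
\end{enumerate}
\end{cor}

In fact, the theorem applies to every side-exchanging symmetry type of smooth surfaces in $\Sp^3$ that is not realized by a great sphere.

\begin{cor}\label{SurfaceCor}
Let $n=3$. If some $\sigma$-equivariant set has smooth boundary and no hemisphere is $\sigma$-equivariant, then $(\cG,\sigma)$ is admissible. Thus Theorem \ref{MainThm} holds for it.
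\end{cor}

For the Clifford torus $\xi_{1,1}$ these conclusions are known by ODE methods. See Alencar \cite{Alencar} and Mazet \cite{Mazet} for the minimal hypersurfaces, and the work of Angenent, Ilmanen and Vel\'azquez described in \cite{Ilmanen} for the self-expanders. To our knowledge, no unstable minimal hypercone with smooth link and finite symmetry group was known to be a limit of smooth self-expanders or of smooth minimal hypersurfaces. Shao--Zou \cite{ShaoZou} and Hoffman--Mart\'in--White \cite{HMW} found non-minimal cones in $\R^3$ with infinitely many self-expanders. Their examples have unbounded genus and come from a different mechanism.

\begin{rem}
J.~Chen \cite[Theorem 1.1]{Chen} considers compact hypersurfaces with one conical singularity at which the cone is approached at a power rate. He shows that each connected self-expander smoothly asymptotic to the cone is the forward blow-up of a smooth flow out of the singularity. By Corollary \ref{LawsonCor}, such a hypersurface has infinitely many smooth evolutions when its link is a Lawson surface.
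\end{rem}

\begin{rem}
We do not prove that the entire solution $V$ is smooth, and we do not determine the topology of the $\Gamma_k$. The symmetry hypothesis is essential to the method.
\end{rem}

\subsection{Overview of the proof of Theorem \ref{MainThm}}
Applying an element of $\cG\setminus G$ and then taking complements defines an involution on $G$-invariant regions. Among its fixed points with the given behavior at infinity, the cone has least energy. The involution therefore acts freely below the energy of the cone. Since the cone is unstable at every small scale, this sublevel set contains odd spheres of every dimension. Lusternik--Schnirelmann theory should then give critical points of finite index whose energies tend to that of the cone. Corlette and Wald \cite{CorletteWald} used this idea, a reflection symmetry together with a singular critical point of infinite index, for an ODE arising from equivariant harmonic maps.

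We carry it out with the Allen--Cahn approximation, following Guaraco \cite{Guaraco} and Gaspar--Guaraco \cite{GasparGuaraco}. As $E$ is infinite, we use a relative energy in the spirit of \cite{DeruelleSchulze,BWRelative,BWMountain}. The key choice is to place the approximation on the cylinder $\R\times\Sp^n$, with $t=\log|\mathbf x|$ and with a weight depending only on $t$. The approximation of the cone is then an exact solution that does not depend on $t$, and the equation is a damped Hamiltonian system in $t$.

Because the weight is log-convex, the relative energy of a critical point controls its $t$-derivative with no error term from the discrepancy; see Lemma \ref{HamiltonLem}. This one identity gives the area bounds, the asymptotic cone, multiplicity one and the convergence to $\cC$. It plays the role of the argument in \cite{BWMountain} that rules out concentration of relative entropy at infinity. Smoothness, including at the origin, comes from the index bound. The {\L}ojasiewicz--Simon inequality \cite{Simon} identifies the asymptotic cone of the blow-up.

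\subsection{Organization}
Section \ref{PrelimSec} sets up notation and states the results we quote. Section \ref{EnergySec} introduces the relative energy and proves two estimates for it. Section \ref{MinMaxSec} contains the min-max construction. In Section \ref{LimitSec} we pass to the limit and obtain the smooth solutions. Section \ref{BlowupSec} treats the blow-up and completes the proof of Theorem \ref{MainThm}. The corollaries are proved in Section \ref{ExampleSec}.

\section{Preliminaries}\label{PrelimSec}

\subsection{Basic notions}
We write $B_R(x)$ for open balls, omitting the center when it is the origin, and $|L|=\cH^{n-1}(L)$. The map $\mathbf x=e^t\theta$ identifies $\R^{n+1}\setminus\{\mathbf 0\}$ with the cylinder $Z=\R\times\Sp^n$, which carries the product metric. Dilations become translations, and the cone over $L$ becomes $\R\times L$. The weight measure of a varifold with respect to the product metric is $\Vert V\Vert_Z$. The slice of a set $\Omega\subset Z$ at height $t$ is $\Omega(t)\subset\Sp^n$.

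\subsection{Weights}
We use two convex functions $f(t)$.
\begin{itemize}
\item $f_E(t)=e^{2t}/4$. For this choice put $t_f=-\infty$.
\item A smooth function $f_0$ with $f_0=0$ on $(-\infty,0]$, $f_0''>0$ on $(0,\infty)$ and $f_0''\ge1$ on $[1,\infty)$. For this choice put $t_f=0$.
\end{itemize}
For either choice define
$$
\omega=e^{nt+f},\qquad a=\frac{\omega'}{\omega}=n+f',\qquad \bar\omega(t)=\int_{-\infty}^t\omega,\qquad b=a\bar\omega-\omega.
$$
Then $a\ge n$ and $a(t)\to\infty$ as $t\to\infty$. Also $b(-\infty)=0$ and $b'=f''\bar\omega$. So $b$ is nonnegative and nondecreasing, it is positive on $(t_f,\infty)$, and it grows at least exponentially.

The weighted area
$$
E_f[\Sigma]=\int_\Sigma\omega\,d\cH^n_Z=\int_\Sigma e^{f(\log|\mathbf x|)}\,d\cH^n
$$
is the area for a smooth conformally flat metric on $\R^{n+1}$. For $f=f_E$ it is $E$. For $f=f_0$ it is Euclidean area inside $B_1$.

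\subsection{Phase transitions}\label{ACSec}
Fix a smooth even function $W$ that equals $\frac{9}{32}(1-u^2)^2$ on $[-2,2]$, has $W'>0$ on $(1,\infty)$, and has bounded second derivative. Let $\bar u$ denote the truncation of $u$ to $[-1,1]$, and put
$$
e_\eps(u)=\frac\eps2|\nabla u|^2+\frac{W(u)}{\eps},\qquad \Psi(u)=\int_{-1}^{\bar u}\sqrt{2W}\in[0,1].
$$
The normalization gives $\Psi(1)=1$, and one has $|\nabla\Psi(u)|\le e_\eps(u)$.

Suppose $\eps_j\to0$ and the energies $e_{\eps_j}(u_j)$ have locally bounded integrals. By Modica's theorem \cite{Modica}, a subsequence of $\bar u_j$ converges in $L^1_{loc}$ to $2\one_\Omega-1$ for some set $\Omega$. The weighted perimeter of $\Omega$ in an open set is at most the lower limit of the weighted energies there. For critical points more is true.

\begin{thm}[\cite{HT,Tonegawa,TW,Guaraco}]\label{ACThm}
Let $\eps_j\to0$. Let $u_j$ be critical points of $\int\omega\,e_{\eps_j}(u)$ on domains exhausting $Z$, with $|u_j|\le1$ and locally bounded energy. After passing to a subsequence, the following hold.
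\begin{enumerate}
\item The measures $e_{\eps_j}(u_j)\,d\mathrm{vol}$ converge to $\Vert V\Vert_Z$, where $V$ is an integral $n$-varifold that is stationary for $E_f$. Moreover $u_j\to2\one_\Omega-1$ in $L^1_{loc}$, with $|D\one_\Omega|\le\Vert V\Vert_Z$.
\item If $n\le6$ and infinitely many $u_j$ are stable in an open set $U$, then $\spt V\cap U$ is a smooth hypersurface that is stable for $E_f$.
\end{enumerate}
\end{thm}

The cited results are local and concern the unweighted energy on a Riemannian manifold. To obtain the version above, apply them on $Z\times\Sp^1$ with the metric $g_Z+\omega^2d\vartheta^2$, to functions independent of $\vartheta$. Stability lifts, because a nonnegative first Dirichlet eigenfunction can be averaged over $\Sp^1$. The limit upstairs has dimension $n+1\le7$. Its singular set is therefore at most zero-dimensional, and being $\Sp^1$-invariant it is empty.

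We also need the following special case of the regularity theory for stable hypersurfaces.

\begin{thm}[\cite{SchoenSimon,Wick}]\label{SSThm}
Let $3\le n\le6$ and let $V$ be a stationary integral $n$-varifold in a Riemannian $(n+1)$-manifold. If $\spt V$ is smooth and stable in a punctured neighborhood of a point, then it is smooth at that point.
\end{thm}

\subsection{Conventions}\label{ConventionSec}
Until Section \ref{ExampleSec}, $3\le n\le6$ and $(\cG,\sigma)$ is admissible. A function $\phi$ on $\Sp^n$ is \emph{$\sigma$-equivariant} if $\phi\circ g=\sigma(g)\phi$ for all $g\in\cG$. Put $J_\eps(\phi)=\int_{\Sp^n}e_\eps(\phi)$. The next lemma fixes the cone of Theorem \ref{MainThm} and its approximations.

\begin{lem}\label{ReferenceLem}
There are a $\sigma$-minimizer $A$ with boundary $L$, numbers $\eps_j\to0$, and minimizers $\phi_j$ of $J_{\eps_j}$ among $\sigma$-equivariant functions, with the following properties. Write $m_j=J_{\eps_j}(\phi_j)$.
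\begin{enumerate}
\item Each $\phi_j$ is a critical point of $J_{\eps_j}$, and $|\phi_j|\le1$.
\item For both weights, $\omega(j)\left(\big|m_j-|L|\big|+\Vert\Psi(\phi_j)-\one_A\Vert_{L^1}\right)\to0$.
\item The lowest eigenvalue $\lambda_j$ of $-\Delta+\eps_j^{-2}W''(\phi_j)$ satisfies $\limsup\lambda_j\le-2(n-1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Equivariant minimizers of $J_\eps$ exist by the direct method. They satisfy Item (1) by truncation and by the principle of symmetric criticality.

The signed distance to the boundary of a $\sigma$-minimizer is $\sigma$-equivariant. Hence so is the usual recovery sequence built from it. By Modica's theorem the minimal energies converge to the least equivariant perimeter, and a subsequence of the minimizers converges to $2\one_A-1$ for a $\sigma$-minimizer $A$. Thinning out the subsequence gives Item (2).

Let $\nu$ be a unit normal to $L$ and let $h$ be the first eigenfunction of its Jacobi operator $-\Delta_L-|A_L|^2-(n-1)$. As $L$ is not an equator, the eigenvalue $\lambda_L$ is at most $-2(n-1)$ by \cite{Simons}. Extend $h\nu$ to a vector field $X$ with $\nabla_\nu X=0$ along $L$, and let $v_j=X\cdot\nabla\phi_j$. Since the energies converge to $|L|$, the measures $\eps_j\nabla\phi_j\otimes\nabla\phi_j\,d\mathrm{vol}$ converge to $\nu\otimes\nu\,d\cH^{n-1}|_L$. In particular $\eps_j\int v_j^2\to\int_Lh^2$. The formula for the limit of the second inner variation \cite{Le,Gaspar} gives
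$$
\int\Big(\eps_j|\nabla v_j|^2+\frac{W''(\phi_j)}{\eps_j}v_j^2\Big)\longrightarrow\lambda_L\int_Lh^2 .
$$
The additional terms in that formula vanish because $X$ is normal and $\nabla_\nu X=0$. This proves Item (3).
\end{proof}

From now on $\cC$ is the cone over this $L$. The dimension restriction gives
\begin{equation}\label{HardyEqn}
2(n-1)>\frac{n^2}{4}.
\end{equation}

\section{The relative energy}\label{EnergySec}
We keep the conventions of Section \ref{ConventionSec} and allow either weight. Let
$$
\cX_j=\left\{u\in H^1([-j,j]\times\Sp^n)\colon u\mbox{ is $G$-invariant and }u(j,\cdot)=\phi_j\right\}.
$$
We regard $\phi_j$ as a $t$-independent element of $\cX_j$. For $u\in\cX_j$ put
$$
J(t)=J_{\eps_j}(u(t,\cdot)),\qquad K(t)=\frac{\eps_j}{2}\int_{\Sp^n}u_t^2,\qquad \cE_j(u)=\int_{-j}^j\omega\,(K+J-m_j)\,dt .
$$
The functional $\cE_j$ is $C^2$ and bounded below. It satisfies the Palais--Smale condition and has Fredholm Hessians.

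For any $g\in\cG\setminus G$, the formula $(\tau u)(t,\theta)=-u(t,g\theta)$ defines the same affine involution $\tau$ of $\cX_j$. It preserves $\cE_j$ and fixes $\phi_j$. The slices of a fixed point of $\tau$ are $\sigma$-equivariant, so they have $J\ge m_j$. Therefore
\begin{equation}\label{FreeEqn}
\tau\mbox{ acts freely on }\{\cE_j<0\}.
\end{equation}

Our first estimate shows that no energy can be gained far from the origin.

\begin{lem}\label{CalibrationLem}
There are $s_0\in\R$ and numbers $\eta_j\to0$ such that, for $j>s_0$ and all $u\in\cX_j$,
$$
\int_{s_0}^j\omega\,(K+J-m_j)\,dt\ge-\eta_j .
$$
\end{lem}

\begin{proof}
Let $d$ be the signed distance to $L$, negative in $A$, and choose $d_0>0$ so that $d$ is smooth on $\{|d|\le d_0\}$. Let $\beta$ be a smooth odd nondecreasing function with $\beta'(0)>0$ and $\beta=\pi/2$ on $[d_0,\infty)$. Define
$$
\xi=\cos\beta(d)\,\nabla d,\qquad Y=\sin\beta(d),\qquad X=\xi+Y\partial_t .
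$$
Then $|X|=1$, and along $\R\times L$ the field $X$ is the outward normal of $\R\times A$.

Since $L$ is minimal, $\Delta d=O(|d|)$. Hence $|\Div\xi|\le C|Y|$. Choose $s_0$ with $a\ge C$ on $[s_0,\infty)$. There
$$
\Div(\omega X)=\omega\,(\Div\xi+aY)
$$
has the sign of $Y$.

Let $\psi=\Psi(u)$, so that $e_{\eps_j}(u)\ge-X\cdot\nabla\psi$. Integrate this against $\omega$ over $(s_0,j)\times\Sp^n$ and apply the divergence theorem. Do the same for $\one_A$ in place of $\psi$, where there is equality. Subtracting gives
\begin{multline*}
\int_{s_0}^j\omega\,(K+J-|L|)\,dt\ge\int(\psi-\one_A)\Div(\omega X)\\
+\omega(s_0)\int_{\{t=s_0\}}Y(\psi-\one_A)-\omega(j)\int_{\Sp^n}Y\big(\Psi(\phi_j)-\one_A\big).
\end{multline*}
As $0\le\psi\le1$, one has $Y(\psi-\one_A)\ge0$ everywhere. So the first two terms on the right are nonnegative. The claim now follows from Item (2) of Lemma \ref{ReferenceLem} and the inequality $\bar\omega\le\omega/n$.
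\end{proof}

The second estimate shows that a critical point with nearly the energy of the cone is nearly independent of $t$.

\begin{lem}\label{HamiltonLem}
If $u$ is a critical point of $\cE_j$ in $\cX_j$, then $|u|\le1$ and
\begin{enumerate}
\item $J\le m_j+K$ on $[-j,j]$;
\item $2\int_{-j}^jK\,dt\le m_j/n$;
\item $2\int_{-j}^jb\,K\,dt\le-\cE_j(u)+m_j\,\bar\omega(-j)$.
\end{enumerate}
\end{lem}

\begin{proof}
By symmetric criticality and elliptic regularity, $u$ is a smooth solution of
$$
u_{tt}+a\,u_t+\Delta_{\Sp^n}u=\eps_j^{-2}W'(u),\qquad u_t(-j,\cdot)=0,\qquad u(j,\cdot)=\phi_j .
$$
The maximum principle gives $|u|\le1$.

Let $H=J-K-m_j$. Multiplying the equation by $\eps_ju_t$ and integrating over $\Sp^n$ gives
$$
H'=2aK\ge0 .
$$
The boundary conditions give $H(j)=-K(j)\le0$ and $H(-j)=J(-j)-m_j\ge-m_j$. Thus $-m_j\le H\le0$. The upper bound is Item (1). Item (2) follows by integrating $H'\ge2nK$.

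Finally, an integration by parts gives
$$
\cE_j(u)=\int_{-j}^j\omega\,(H+2K)\,dt=\bar\omega(j)H(j)-\bar\omega(-j)H(-j)-2\int_{-j}^j(a\bar\omega-\omega)K\,dt .
$$
Together with the bounds on $H$, this is Item (3).
\end{proof}

\section{Min-max theory for the relative energy}\label{MinMaxSec}
This section produces the critical points that we need.

\begin{prop}\label{MinMaxProp}
For each $k\ge1$ there is $j(k)\geq k$ such that, for every $j\ge j(k)$, the functional $\cE_j$ has a critical point $u^k_j\in\cX_j$ with $\cE_j(u_j^k)<0$ and with Morse index at most $k$ in $\cX_j$. Moreover,
$$
\delta_k:=\sup_{j\ge j(k)}\big(-\cE_j(u^k_j)\big)\longrightarrow0\quad\mbox{as }k\to\infty .
$$
\end{prop}

\begin{proof}
By \eqref{FreeEqn}, $\{\cE_j<0\}/\tau$ is a Hilbert manifold. Let $w$ be the class in its first $\mathbb Z_2$-cohomology group that classifies the double cover. Define
$$
c^k_j=\inf\left\{c\le0\colon w^k\ne0\mbox{ on }\{\cE_j<c\}/\tau\right\}.
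$$

{\bf Step 1: $c^k_j$ is defined and negative for large $j$.}
Let $\chi_j>0$ be the eigenfunction for $\lambda_j$, with $\int\chi_j^2=1$. The potential $W''(\phi_j)$ is $\cG$-invariant, so $\chi_j$ is too. Hence, for $\zeta\in C_c^\infty((-j,j))$,
$$
\tau(\phi_j+\zeta\chi_j)=\phi_j-\zeta\chi_j .
$$
The function $\phi_j$ is a critical point of $\cE_j$ with value $0$. Its second variation in the direction $\zeta\chi_j$ is
$$
\eps_j\int\omega\,(\zeta'^2+\lambda_j\zeta^2)\,dt .
$$

By \eqref{HardyEqn} we may fix $\lambda$ with $-2(n-1)<\lambda<-n^2/4$. For $\zeta=e^{-nt/2}\eta$ one has
$$
\int e^{nt}(\zeta'^2+\lambda\zeta^2)\,dt=\int\Big(\eta'^2+\big(\lambda+\tfrac{n^2}{4}\big)\eta^2\Big)dt,
$$
which is negative when $\eta$ is a long cutoff function. Since $e^{-nt}\omega\to1$ as $t\to-\infty$, translating $\zeta$ to the left gives functions $\zeta_0,\dots,\zeta_k$ with disjoint supports and
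\begin{equation}\label{NegativeEqn}
\int\omega\,(\zeta_i'^2+\lambda\zeta_i^2)\,dt<0 .
\end{equation}

Choose $j(k)\ge k$ so that, for $j\ge j(k)$, these supports lie in $(-j,j)$ and $\lambda_j<\lambda$. A small sphere about $\phi_j$ in the span of the $\zeta_i\chi_j$ then lies in $\{\cE_j<c\}$ for some $c<0$, and $\tau$ acts on it antipodally. Its quotient is $\R P^k$, on which $w^k\neq0$. Thus $-\infty<c^k_j<0$.

{\bf Step 2: $\inf_{j\ge j(k)}c^k_j\to0$ as $k\to\infty$.}
Let $\gamma_1,\gamma_2,\dots$ be continuous compactly supported functions on $(-\infty,s_0)\times\Sp^n$ that are dense in $L^1$. Define
$$
\ell_i(u)=\int_{[-j,j]\times\Sp^n}(\bar u-\tau\bar u)\,\gamma_i .
$$
Each $\ell_i$ is continuous on $\cX_j$ and satisfies $\ell_i\circ\tau=-\ell_i$.

Suppose the claim fails. Then there are $\delta>0$ and sequences $k\to\infty$ and $j=j_k\ge j(k)$ with $c^k_j<-\delta$. The map $(\ell_1,\dots,\ell_k)$ must vanish at some point $u_k$ of $\{\cE_j<-\delta\}$. Otherwise it would induce a map to $\R P^{k-1}$ pulling the generator back to $w$, and then $w^k$ would vanish on $\{\cE_j<-\delta\}/\tau$.

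By Lemma \ref{CalibrationLem},
$$
\int_{(-j,s_0)\times\Sp^n}\omega\,e_{\eps_j}(u_k)\le m_j\,\bar\omega(s_0)-\delta+\eta_j .
$$
By Modica's theorem, a subsequence of $\bar u_k$ converges on $(-\infty,s_0)\times\Sp^n$ to $2\one_\Omega-1$, where $\Omega$ has weighted perimeter at most $|L|\,\bar\omega(s_0)-\delta$. The limit is fixed by $\tau$, since each $\ell_i(u_k)$ vanishes for large $k$. Hence almost every slice $\Omega(t)$ is $\sigma$-equivariant and has perimeter at least $|L|$. By slicing, $\Omega$ has weighted perimeter at least $|L|\,\bar\omega(s_0)$. This is a contradiction.

{\bf Step 3: The index bound.}
There is a critical point at level $c=c^k_j$ with Morse index at most $k$. This is a standard property of cohomological min-max values \cite{LazerSolimini,Ghoussoub}, and we recall the reason.

By the Palais--Smale condition $c$ is a critical value, and the critical points at nearby levels form a compact set. By the Marino--Prodi theorem, $\cE_j$ can be approximated in $C^2$, on the quotient manifold, by functionals that satisfy the Palais--Smale condition near level $c$ and have only nondegenerate critical points there. For such a functional, $w^k$ vanishes on a sublevel set slightly below $c$ and does not vanish on one slightly above $c$. The relative cohomology of this pair is therefore nonzero in degree $k$. So there is a critical point of index $k$ between the two levels. In the limit these points converge to a critical point of $\cE_j$ at level $c$, and the index is lower semicontinuous.

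We take $u^k_j$ to be this critical point. Steps 1 and 2 give the remaining assertions.
\end{proof}

\section{The min-max limits and their properties}\label{LimitSec}
We now let $j\to\infty$ with $k$ fixed. We only consider $k$ so large that $\delta_k\le1$.

\begin{prop}\label{LimitProp}
For either weight there are $G$-invariant integral varifolds $V_k$ in $\R^{n+1}$, stationary for $E_f$, with the following properties.
\begin{enumerate}
\item For all $R>0$, $\Vert V_k\Vert(B_R)\le CR^n$, where $C$ does not depend on $k$.
\item For fixed $k$, the dilations $\rho V_k$ converge as varifolds to $\cC$, with multiplicity one, as $\rho\to0^+$.
\item As $k\to\infty$, $V_k$ converges to $\cC$ with multiplicity one in the region $\{t>t_f\}$.
\item The support of $V_k$ is a smooth hypersurface of $\R^{n+1}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $I=(t_1,t_2)$ be a bounded interval. By Item (1) of Lemma \ref{HamiltonLem}, for large $j$,
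$$
\int_{I\times\Sp^n}e_{\eps_j}(u_j^k)=\int_I(J+K)\,dt\le m_j|I|+2\int_IK\,dt .
$$
By Item (2) of that lemma the right side is bounded. So Theorem \ref{ACThm} gives a varifold $V_k$ and a set $\Omega_k$ in $Z$. Items (2) and (3) of the lemma, and the monotonicity of $b$, give
\begin{equation}\label{MassEqn}
\Vert V_k\Vert_Z(I\times\Sp^n)\le|L||I|+\min\Big\{\frac{|L|}{n},\frac{\delta_k}{b(t_1)}\Big\},
\end{equation}
where the second entry is omitted if $t_1\le t_f$. This proves Item (1). It follows by a cutoff argument that $V_k$ is stationary across the origin.

By the Cauchy--Schwarz inequality,
$$
\int_{\Sp^n}\big|\partial_t\Psi(u^k_j)\big|\le2\sqrt{JK}\le2\sqrt{m_jK}+2K .
$$
Integrate this over $(t,j)$, use Item (3) of Lemma \ref{HamiltonLem} and let $j\to\infty$. For almost every $t>t_f$ we obtain
\begin{equation}\label{SliceEqn}
\cH^n\big(\Omega_k(t)\,\triangle\,A\big)\le C\sqrt{\delta_k}\,\Big(\int_t^\infty\frac1b\Big)^{1/2}+\frac{\delta_k}{b(t)} .
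\end{equation}

Now fix $k$ and translate by $-t_i$, where $t_i\to\infty$. By \eqref{SliceEqn} the translates of $\Omega_k$ converge to $\R\times A$. Since $|D\one_{\Omega_k}|\le\Vert V_k\Vert_Z$, any limit of the translated weight measures dominates the area measure of $\R\times L$. By \eqref{MassEqn} it equals that measure. Hence the perimeters converge, and the part of $V_k$ in excess of $\partial^*\Omega_k$ has mass tending to zero. Reshetnyak's continuity theorem then gives varifold convergence. This proves Item (2). The same argument with $\delta_k\to0$ proves Item (3).

It remains to prove Item (4). Suppose $u^k_j$ is unstable in a $G$-invariant open set $U$ with compact closure in $(-j,j)\times\Sp^n$. Averaging a nonnegative first Dirichlet eigenfunction over $G$ gives a $G$-invariant negative direction supported in $\overline U$. So, among any $k+1$ disjoint sets of this kind, $u^k_j$ is stable in at least one. By Theorem \ref{ACThm}, $\spt V_k$ is smooth and stable in at least one of them.

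Fix $x\in\R^{n+1}$, possibly the origin. Suppose there is no punctured ball about $x$ in which $\spt V_k$ is smooth and stable. A singular point, or the support of a destabilizing variation, in a punctured ball lies in a smaller annulus. So we can find $k+1$ arbitrarily small annuli centered at $x$, with disjoint closures, in none of which $\spt V_k$ is smooth and stable. As $G$ is finite, their $G$-orbits are disjoint and have compact closure in $Z$. This contradicts the previous paragraph. Theorem \ref{SSThm} now shows that $\spt V_k$ is smooth at $x$.
\end{proof}

\begin{proof}[Proof of Item (1) of Theorem \ref{MainThm}]
Take $f=f_E$ and $\Gamma_k=\spt V_k$. This is a smooth self-expander, and $V_k$ has constant multiplicity on each of its components.

The flow $s\mapsto\sqrt s\,V_k$ converges to $\cC$ as $s\to0^+$, by Item (2) of Proposition \ref{LimitProp}. By Huisken's monotonicity formula, its Gaussian density ratios are close to one near any point of $\cC\setminus\{\mathbf 0\}$ at small times. Hence it has multiplicity one there. White's local regularity theorem \cite{WhiteRegularity} and interior estimates give smooth convergence as $s\to0^+$; compare \cite[Proposition 3.3]{BWCompact}. Thus $\Gamma_k$ is smoothly asymptotic to $\cC$. There are no closed self-expanders, and $L$ is connected. So $\Gamma_k$ is connected and $V_k$ has multiplicity one.

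By Items (1) and (3) of Proposition \ref{LimitProp}, $\Gamma_k\to\cC$ as varifolds in $\R^{n+1}$. By Allard's theorem the convergence is smooth away from the origin. Each $\Gamma_k$ is smooth and $\cC$ is not, so infinitely many of the $\Gamma_k$ are distinct.

Let $h$ and $\lambda_L$ be as in the proof of Lemma \ref{ReferenceLem}. The second variation of $E$ at $\R\times L$ in the direction $\zeta h$ is
$$
\int_L h^2\int\omega\,(\zeta'^2+\lambda_L\zeta^2)\,dt.
$$
By \eqref{NegativeEqn} there are arbitrarily many negative directions with disjoint compact supports in $Z$. They persist under smooth convergence, so the index of $\Gamma_k$ tends to infinity.
\end{proof}

For the Euclidean statement we need a standard consequence of low density.

\begin{lem}\label{LowDensityLem}
Let $V$ be a stationary integral $n$-varifold in $\R^{n+1}$ with density less than $2$ at every point. Suppose $V$ is a limit of smooth hypersurfaces without boundary, with integer multiplicities and locally uniformly bounded mean curvature. Then $\dim\sing V\le n-3$, and $\sing V$ is discrete if $n=3$.
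\end{lem}

\begin{proof}
By \cite{WhiteCurrents}, $V$ and all its iterated tangent cones have no boundary modulo $2$. A tangent cone invariant under an $(n-1)$-plane therefore consists of an even number of half-planes, counted with multiplicity. There are fewer than four, so the cone is a hyperplane of multiplicity one.

Now consider a tangent cone invariant under an $(n-2)$-plane. By the above and Allard's theorem, the link of its cross-section is a smooth embedded geodesic of multiplicity one in $\Sp^2$. So this cone is a hyperplane too. The lemma follows from Federer's dimension reduction.
\end{proof}

\begin{prop}\label{EuclidProp}
If $\cC$ has density less than $2$, then $\cC\cap B_1$ is a varifold limit of smooth minimal hypersurfaces of $B_1$.
\end{prop}

\begin{proof}
Take $f=f_0$ and let $V_\infty$ be a subsequential limit of the $V_k$. It is stationary for $E_{f_0}$, and it equals $\cC$ outside $\bar B_1$ by Item (3) of Proposition \ref{LimitProp}. The gradient of $f_0(\log|\mathbf x|)$ vanishes on $\bar B_1$ and is tangent to $\cC$. Hence $V_\infty$ is stationary for the Euclidean area on all of $\R^{n+1}$. By the monotonicity formula its density is everywhere at most that of $\cC$.

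By Lemma \ref{LowDensityLem}, the set $\cC\setminus(\sing V_\infty\cup\{\mathbf 0\})$ is connected and dense in $\cC$. Consider the points of this set near which $V_\infty$ and $\cC$ coincide. They form a nonempty open subset, which is also closed by unique continuation. So $V_\infty\geq\cC$. The difference is a stationary varifold with compact support, and hence $V_\infty=\cC$.

By Allard's theorem, for large $k$ the varifold $V_k$ has multiplicity one in $B_1\setminus B_{1/2}$. Every component of $\spt V_k\cap B_1$ meets this region, as there are no closed minimal hypersurfaces in $\R^{n+1}$. Thus the $\spt V_k\cap B_1$ are smooth minimal hypersurfaces converging to $\cC\cap B_1$.
\end{proof}

\section{Blow-up and proof of Theorem \ref{MainThm}}\label{BlowupSec}
Here $f=f_E$, and $\Gamma_k$ are the self-expanders constructed above, viewed in $Z$. The main point is that $\Gamma_k$ cannot drift from $\cC$ to a nearby minimal cone over a long range of scales.

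For a small function $v$ on $L$, let $\mathcal A(v)$ be the area of its normal graph in $\Sp^n$, and let $\mathcal M(v)$ be the $L^2$-gradient of $\mathcal A$. The {\L}ojasiewicz--Simon inequality \cite{Simon} provides $\eta>0$, $\alpha\in(0,\frac12]$ and $C$ such that
\begin{equation}\label{LojEqn}
\big|\mathcal A(v)-|L|\big|^{1-\alpha}\le C\Vert\mathcal M(v)\Vert_{L^2}\qquad\mbox{whenever }\Vert v\Vert_{C^4}\le\eta .
\end{equation}
We take $\eta$ so small that none of these graphs is an equator.

Let $t_k$ be the infimum of those $s$ for which $\Gamma_k\cap\{s<t<1\}$ is the normal graph over $(s,1)\times L$ of a function $v_k$ with $\Vert v_k\Vert_{C^4}\le\eta$. As $\Gamma_k$ is smooth near the origin, $t_k>-\infty$. As $\Gamma_k\to\cC$ smoothly away from the origin, $t_k\to-\infty$. Define
$$
D_k(s)=|L|-\int_{\Gamma_k\cap\{t=s\}}|\nabla_{\Gamma_k}t|\,d\cH^{n-1}_Z .
$$

\begin{lem}\label{DriftLem}
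The function $D_k$ is nonnegative and nonincreasing. For $t_k+1<s<-2$,
\begin{gather}
D_k(s)^{1-\alpha}\le C\big(D_k(s-1)-D_k(s+1)\big)^{1/2},\label{GapEqn}\\
\Vert v_k(s)\Vert_{L^2}\le\sup_{-2\le t\le0}\Vert v_k(t)\Vert_{L^2}+CD_k(s)^\alpha,\label{DriftEqn}
\end{gather}
where $C$ does not depend on $k$ or $s$.
\end{lem}

\begin{proof}
We omit the index $k$. Test the stationarity of $\Gamma$ with vector fields $\zeta(t)\partial_t$. With $\nu$ the unit normal in $Z$, this gives
$$
-D'(s)=a(s)\int_{\Gamma\cap\{t=s\}}\frac{(\nu\cdot\partial_t)^2}{|\nabla_\Gamma t|}\geq0 .
$$
Since $\Gamma$ is smoothly asymptotic to $\cC$, one has $D(\infty)=0$ and so $D\ge0$. In the graphical region,
\begin{equation}\label{DissipationEqn}
-D'\ge c\Vert v_t\Vert_{L^2}^2,\qquad D\le\big|\mathcal A(v)-|L|\big|+C\Vert v_t\Vert_{L^2}^2 .
\end{equation}

For $t<1$, the equation for $v$ has the form $\mathcal M(v)=O(|v_t|+|\nabla v_t|+|v_{tt}|)$. It depends explicitly on $t$ only through the term $a(t)\,\nu\cdot\partial_t$, which is a bounded multiple of $v_t$. Differentiating in $t$, we see that $v_t$ solves a homogeneous linear elliptic equation with uniformly controlled coefficients. Interior estimates and \eqref{DissipationEqn} give, for $t_k+1<s<0$,
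$$
\Vert\mathcal M(v(s))\Vert_{L^2}+\Vert v_t(s)\Vert_{L^2}\le C\big(D(s-1)-D(s+1)\big)^{1/2}.
$$
Combining this with \eqref{LojEqn} and \eqref{DissipationEqn} proves \eqref{GapEqn} on this range.

Put $d_i=D(s+2i)$. As long as $s+2i+2\le0$, estimate \eqref{GapEqn} at $s+2i+1$ gives $d_{i+1}^{1-\alpha}\le C(d_i-d_{i+1})^{1/2}$. We claim that
$$
(d_i-d_{i+1})^{1/2}\le C(d_i^\alpha-d_{i+1}^\alpha).
$$
If $d_{i+1}\ge d_i/2$, this follows from $d_i^\alpha-d_{i+1}^\alpha\ge\alpha d_i^{\alpha-1}(d_i-d_{i+1})$. If $d_{i+1}<d_i/2$, it follows from $d_i^{1/2}\le Cd_i^\alpha$, which holds because $D\le|L|$.

By \eqref{DissipationEqn}, the integral of $\Vert v_t\Vert_{L^2}$ over $(s+2i,s+2i+2)$ is at most $C(d_i-d_{i+1})^{1/2}$. Summing over $i$ proves \eqref{DriftEqn}.
\end{proof}

\begin{proof}[Proof of Items (2) and (3) of Theorem \ref{MainThm}]
Let $\rho_k=e^{t_k}$. The hypersurfaces $\rho_k^{-1}\Gamma_k$ have uniformly bounded area ratios about the origin, and their mean curvature tends to zero locally uniformly. A subsequence therefore converges to a $G$-invariant stationary integral varifold $V$. On $\{t>0\}$ the convergence is smooth, and $V$ is the graph of a function $v$ with multiplicity one.

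Let $D(s)=\lim_kD_k(s+t_k)$ for $s>0$. This function is nonnegative and nonincreasing, and it satisfies \eqref{GapEqn} for $s>1$. Hence $D(s)\to0$ as $s\to\infty$. The supremum in \eqref{DriftEqn} tends to zero as $k\to\infty$, so
$$
\Vert v(s)\Vert_{L^2}\le CD(s)^\alpha\longrightarrow0 .
$$
By interpolation and elliptic estimates, $V$ is smoothly asymptotic to $\cC$.

We have $V\ne\cC$. Otherwise Allard's theorem would give smooth convergence to $\cC$ near $\{t=0\}$, contradicting the definition of $t_k$.

If $V$ were a cone about $x_0$, it would equal $\cC+x_0$. Its only singular point $x_0$ would then be fixed by $G$. So it suffices to show that $G$ fixes no unit vector. Suppose it does. The group $\cG/G$ acts on the subspace fixed by $G$, so there is a unit vector $e$ for which either $ge=\sigma(g)e$ for all $g\in\cG$, or $ge=e$ for all $g\in\cG$. In the first case a hemisphere is $\sigma$-equivariant. In the second case $e\in L$, because $e$ is fixed by an isometry that exchanges the sides of $L$. The unit normal to $L$ at $e$ is then a vector of the first kind. Both cases contradict admissibility, and Item (2) is proved.

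By monotonicity, the density of $V$ is everywhere at most that of $\cC$. Also $\sing V$ is compact. Item (3) now follows from Lemma \ref{LowDensityLem} and Proposition \ref{EuclidProp}.
\end{proof}

\section{Equivariant minimizers in $\Sp^3$ and proof of the corollaries}\label{ExampleSec}

\subsection{The Lawson surfaces}
View $\Sp^3$ in $\mathbb C^2$, with coordinates $x_i+\sqrt{-1}\,y_i=r_ie^{\sqrt{-1}\theta_i}$ for $i=1,2$. Fix integers $p_1,p_2\ge2$. Let $G$ be the group of order $4p_1p_2$ generated by the maps $\theta_i\mapsto-\theta_i$ and $\theta_i\mapsto\theta_i+2\pi/p_i$. Let $\varrho_i$ be the reflection $\theta_i\mapsto\pi/p_i-\theta_i$. Put $\cG=G\cup\varrho_1\varrho_2G$, and let $\sigma$ have kernel $G$. As $G$ fixes no unit vector, no hemisphere is $\sigma$-equivariant.

Consider the convex tetrahedron
$$
\cT=\left\{|\theta_1|\le\frac{\pi}{2p_1},\ |\theta_2|\le\frac{\pi}{2p_2}\right\}.
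$$
Let $F_i$ be the union of its two faces on which $|\theta_i|=\pi/(2p_i)$, and let $Q=F_1\cap F_2$. This is a geodesic quadrilateral. Lawson \cite{Lawson} spans $Q$ by an embedded minimal disc $\Delta\subset\cT$ and reflects it repeatedly across its edges. The half-turns about these edges belong to $\cG$. The result is the smooth surface $\xi_{p_1-1,p_2-1}$, which consists of $2p_1p_2$ copies of $\Delta$.

For a function $v\colon\cT\to\{\pm1\}$ of bounded variation, define
$$
P(v)=\cH^2(\mbox{interior jump set of }v)+\cH^2(F_1\cap\{v=-1\})+\cH^2(F_2\cap\{v=1\}).
$$
The sliding argument in the next lemma follows Kapouleas and Wiygul \cite{KW}.

\begin{lem}\label{PlateauLem}
The functional $P$ has a unique minimizer $v_0$, and its jump set is $\Delta$. The disc $\Delta$ is invariant under $y_i\mapsto-y_i$, and $\Delta\cap\{y_1>0,\ y_2>0\}$ is connected.
\end{lem}

\begin{proof}
Minimizing $P$ is the Plateau problem for $Q$ among integral currents in $\cT$. As $\cT$ is convex, the support $\Delta'$ of a minimizer is a smooth minimal surface away from $Q$.

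Let $R_s$ be the rotation by angle $s$ in the $(x_1,x_2)$-plane. The tetrahedron is given by $x_i\ge|y_i|\cot(\pi/2p_i)$ for $i=1,2$. So the orbits of $R_s$ that meet $\cT$ are parametrized by the solid ellipse
$$
\frac{y_1^2}{\sin^2(\pi/2p_1)}+\frac{y_2^2}{\sin^2(\pi/2p_2)}\le1 .
$$
Each of them meets $\cT$ in an arc of angle at most $\pi/2$. The arc is a single point exactly for the orbits through $Q$, which lie over the boundary of the ellipse. In particular, $R_sQ\cap\cT=\emptyset$ for $0<|s|\le\pi$.

Suppose $R_s\Delta$ meets $\Delta'$ for some $s\in(0,\pi]$, and take the largest such $s$. Then $s\le\pi/2$. The contact is at interior points of both surfaces, and it is one-sided by maximality. The strong maximum principle gives $R_s\Delta\subset\Delta'$. This is impossible, since $R_sQ$ misses $\cT$. Negative $s$ are treated in the same way.

Both $\Delta$ and $\Delta'$ span $Q$, so both meet every orbit over the ellipse. Hence they coincide and form a graph over the ellipse. The symmetry follows from uniqueness, and the connectedness follows from the graph property.
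\end{proof}

\begin{prop}\label{LawsonProp}
The boundary of every $\sigma$-minimizer is $\xi_{p_1-1,p_2-1}$ or its image under $\varrho_1$.
\end{prop}

\begin{proof}
Let $u=2\one_A-1$ for a $\sigma$-equivariant set $A$ of finite perimeter, and put $\cT_+=\cT\cap\{y_1>0,\ y_2>0\}$. The chamber $\{0<\theta_i<\pi/p_i,\ i=1,2\}$ is a fundamental domain for $G$. Up to a null set it is the union of $\cT_+$ and its images under $\varrho_1$, $\varrho_2$ and $\varrho_1\varrho_2$. Define $u_1=u$ and $u_2=u\circ\varrho_1$ on $\cT_+$. Equivariance gives $u\circ\varrho_2=-u_2$ and $u\circ\varrho_1\varrho_2=-u_1$ there.

Write $S(u_i)$ for the jump set of $u_i$ in the interior of $\cT_+$. The function $u$ does not jump across the mirrors of $G$. Hence the perimeter of $A$ equals
$$
8p_1p_2\Big(\cH^2(S(u_1))+\cH^2(S(u_2))+\cH^2(F_1\cap\{u_1\ne u_2\})+\cH^2(F_2\cap\{u_1=u_2\})\Big),
$$
where only the parts of the faces in $\cT_+$ are counted.

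Let $v=u_1u_2$, extended evenly in $y_1$ and $y_2$ to $\cT$. In $\cT_+$ its jump set lies in $S(u_1)\cup S(u_2)$. So the bracket is at least $P(v)/4$, and by Lemma \ref{PlateauLem} the perimeter of $A$ is at least $2p_1p_2\cH^2(\Delta)$. The choice $u_1=v_0$, $u_2=1$ attains this value, and its boundary is Lawson's surface.

Suppose equality holds. Then $v=v_0$, and up to null sets $S(u_1)$ and $S(u_2)$ are disjoint with union $\Delta\cap\cT_+$. This surface is connected, so by the constancy theorem one of the two jump sets is empty. Thus one of $u_1,u_2$ is constant and the other is $\pm v_0$. These two cases give the two surfaces in the statement.
\end{proof}

\begin{proof}[Proof of Corollary \ref{LawsonCor}]
Take $p_1=m+1$ and $p_2=l+1$. By Proposition \ref{LawsonProp} the pair $(\cG,\sigma)$ is admissible, and every $\sigma$-minimizer is bounded by a congruent copy of $\xi_{m,l}$. So Theorem \ref{MainThm} applies to its cone.

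If $l=1$, the set $\{\cos2\theta_2>0\}$ is $\sigma$-equivariant and is bounded by two great spheres. By Proposition \ref{LawsonProp} it is not a $\sigma$-minimizer. Hence $|\xi_{g,1}|<8\pi$, and the cone has density less than $2$. Item (3) of Theorem \ref{MainThm} gives (a) and (b).
\end{proof}

\subsection{Other symmetry types}

\begin{proof}[Proof of Corollary \ref{SurfaceCor}]
Let $S$ be the smooth boundary of a $\sigma$-equivariant set. It contains the fixed points of every element of $\cG\setminus G$.

We first show that $\cG\setminus G$ contains no reflection in a great sphere. The mirror of such a reflection would be a component of $S$. It would be $\cG$-invariant, because its images under $\cG$ also lie in $S$ and any two great spheres meet. A hemisphere bounded by it would then be $\sigma$-equivariant, contrary to hypothesis.

Now let $A$ be a $\sigma$-minimizer. Its boundary is stationary under $\cG$-invariant vector fields, and hence, by averaging, under all vector fields. The usual compactness argument for minimizing sets uses only cutting and pasting along spheres, which respects equivariance. So blow-ups of $A$ at a point converge, together with their perimeters, to cones that minimize among sets equivariant under the stabilizer of the point. The same holds for iterated blow-ups.

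Consider a second blow-up, taken at a point other than the vertex of the first. It has the form $A'\times\R$ with $A'\subset\R^2$ a cone. The relevant group $\cG'$ is the pointwise stabilizer of a great circle. We claim that $A'$, if it has nonempty boundary, is a half-plane.

If $\cG'\subset G$, then $A'\times\R$ minimizes among all sets. Indeed, in any ball about the origin the largest minimizer with the given exterior data is $\cG'$-invariant. The claim follows in this case.

Otherwise the great circle lies in $S$, and $\cG'$ preserves the tangent planes of $S$ along it. Since $\cG\setminus G$ contains no reflection, $\cG'$ consists of the identity and the half-turn about the circle. Then $\partial A'$ consists of $N$ full lines. If $N>1$, every sector has angle less than $\pi$. Remove a triangular tip from one sector of $A'$ and add the opposite tip. This is equivariant and decreases length. Doing it over a long interval of the $\R$ factor decreases perimeter, which contradicts minimality. So $N=1$ and the claim holds.

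By Allard's theorem, every tangent cone of $\partial A$ therefore has a smooth link of multiplicity one in $\Sp^2$. This link is a single great circle. A second application of Allard's theorem shows that $\partial A$ is smooth. Hence $(\cG,\sigma)$ is admissible.
\end{proof}

\end{document}
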